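# Non-elliptic Nonlinear Schrödinger Equations: Invariant Tori for Polynomial Dispersion Relations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $i\partial_tu=P(-i\nabla)u+f(|u|^2)u$ on $\mathbb T^d$ has analytic, reducible, time quasi-periodic solutions with any number of frequencies. The symbol $P$ is an arbitrary polynomial with rational coefficients and degree at least two. No ellipticity and no external parameters are used. The result applies in particular to the hyperbolic Schrödinger equation of deep water waves.

**Contents**

1. Introduction and statement of the Theorem
2. Generic sites and resonant blocks
3. The initial step
4. The small divisors
5. Proof of the Theorem

## 1. Introduction and statement of the Theorem

Let $P$ be a polynomial in $d$ variables, with rational coefficients and of degree $D\ge2$. The subject of this paper is the equation
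$$i\partial_tu=P(-i\nabla)u+f(|u|^2)u,\qquad x\in\mathbb T^d=\mathbb R^d/(2\pi\mathbb Z)^d.\tag{1.1}$$
The function $f$ is real analytic near $0$, with
$$f(z)=\kappa z^p+O(z^{p+1}),\qquad \kappa\ne0,\quad p\ge1.$$
Nothing else is assumed about $P$. Its level sets may be unbounded or singular, and may contain lines. The basic example is the hyperbolic nonlinear Schrödinger equation (NLS)
$$i\partial_tu+\partial_{x_1}^2u-\partial_{x_2}^2u=\kappa|u|^2u.\tag{1.2}$$

After rescaling time, we may and do assume that $P$ has integer coefficients. Fix $b\ge2$ *sites* $k_1,\dots,k_b\in\mathbb Z^d$. The linear equation has the solutions
$$\delta\sum_{j=1}^ba_je^{i(k_j\cdot x-P(k_j)t)},\qquad a\in(0,1)^b,\tag{1.3}$$
all of period $2\pi$ in time. For $P=|\xi|^2$, generic sites and small $\delta$, many of them are known to continue to quasi-periodic solutions of (1.1). The proofs use the geometry of spheres. We show that the conclusion holds for every $P$.

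### 1.1 Multi-phase Fourier series

Let $e_1,\dots,e_b$ be the standard basis of $\mathbb Z^b$. For $m\in\mathbb Z^b$ put
$$|m|=\sum|m_j|,\qquad s(m)=\sum m_j,\qquad k(m)=\sum m_jk_j,$$
and let
$$\Lambda_\pm=\{m:s(m)=\pm1\},\qquad \Lambda=\Lambda_+\cup\Lambda_-,\qquad \Lambda_0=\{m:s(m)=0\}.$$
We look for solutions of the form
$$u(t,x)=\delta\sum_{m\in\Lambda_+}w_m\,e^{i(k(m)\cdot x-m\cdot\omega t)},\qquad w_m\in\mathbb R.\tag{1.4}$$
Let $\mathbf a$ be the sequence on $\Lambda$ equal to $a_j$ at $\pm e_j$ and to zero elsewhere. Then (1.3) is (1.4) with $w=\mathbf a$ and $\omega=\omega^0:=(P(k_1),\dots,P(k_b))$.

The linear resonances are described by the odd, integer-valued function
$$\lambda(m)=\pm P(\pm k(m))-m\cdot\omega^0,\qquad m\in\Lambda_\pm.\tag{1.5}$$
It vanishes at the points $\pm e_j$. Let
$$\mathsf P(v_1,\dots,v_D)=\partial_{v_1}\cdots\partial_{v_D}P .$$
This is a constant. It is also the iterated finite difference of $P$ with steps $v_1,\dots,v_D$.

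**Definition.** The sites are *$H$-generic* if

- **(G1)** $\mathsf P(k(\nu_1),\dots,k(\nu_D))\ne0$ for all $\nu_1,\dots,\nu_D\in\Lambda_0$ with $0<|\nu_j|\le H$;
- **(G2)** $\lambda(m)\ne0$ for all $m\in\Lambda_+\setminus\{e_1,\dots,e_b\}$ with $|m|\le H$.

These conditions exclude only the zero set of a nonzero polynomial in $(k_1,\dots,k_b)$; see Lemma 2.1.

The nonlinear frequency shift is the polynomial map $\Omega$ given by
$$\Omega_j(a)=\frac{\kappa}{p+1}\frac{\partial h}{\partial I_j}(a_1^2,\dots,a_b^2),\qquad h(I)=\sum_{\beta\in\mathbb Z_{\ge0}^b,\ |\beta|=p+1}\Big(\frac{(p+1)!}{\beta!}\Big)^2I^\beta.\tag{1.6}$$
For $p=1$ this is $\Omega_j=\kappa(2\sum_la_l^2-a_j^2)$.

**Theorem.** *There is an integer $H=H(b,p,D)$ with the following property. Let the sites be $H$-generic. Then for small $\delta>0$ there are compact sets $\mathcal G_\delta\subset(\delta,1)^b$, with*
$$\lim_{\delta\to0}\operatorname{meas}\mathcal G_\delta=1,$$
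*such that for every $a\in\mathcal G_\delta$ equation (1.1) has a solution (1.4) satisfying*
$$\omega=\omega^0+\delta^{2p}\Omega(a),\qquad \sum_{m\in\Lambda_+}|w_m-\mathbf a_m|\,e^{|m|}\le\delta .$$
*The components of $\omega$ are rationally independent.*

*Moreover, the solution is reducible. The matrix $\mathcal H$ of the linearized equation, defined in (1.9), is conjugate to a direct sum of matrices of size at most $(2H+1)^b$. The conjugating matrix is within $\delta$ of the identity in the norm (1.10) with $\sigma=1$.*

These solutions are global, real analytic in $(t,x)$, and have exactly $b$ independent frequencies. For $b>d+1$ they are therefore not orbits of the group of translations and phase rotations.

### 1.2 Comments on the Theorem

For $P=|\xi|^2$ and $d\ge2$, quasi-periodic solutions were first obtained by Bourgain [B1, B2], who developed the method of Craig and Wayne [CW]. Eliasson and Kuksin [EK] proved reducibility. These results use external parameters, as does the extension to general flat tori in [BM].

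Without parameters, the problem was solved by Geng, Xu and You [GXY] for the cubic equation on $\mathbb T^2$, and by W.-M. Wang [W] and Procesi and Procesi [PP1, PP2] in every dimension. The closest result to ours is [PP2], which gives reducible tori for (1.1) when $P=|\xi|^2$. Wang's theorem, also for the Laplacian, gives existence and allows higher order terms that depend on $x$. More recently, You and Yuan [YY] have treated quasi-linear Schrödinger equations with $b\le d$ frequencies.

Three properties of the Laplacian are lost for general $P$.

1. Its spectrum splits into finite, well separated clusters. For (1.2), the eigenvalue $0$ has infinite multiplicity, and its modes form infinite chains of neighbours along the null lines.
2. The difference of two resonance equations is linear in the Fourier mode. The genericity arguments of [W, PP1, PP2] use this fact, which fails for $D>2$.
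3. At leading order, only finitely many Fourier modes of $u$ resonate with modes of $\bar u$. For (1.2) infinitely many do, so non-selfadjoint blocks occur at arbitrarily high frequency.

Some condition on the sites is necessary. Suppose that they are distinct and lie on a line along which $P(\xi)=c+v\cdot\xi$. Then every solution of the form (1.4) satisfies
$$u(t,x+vt)=u(0,x)\exp\big(-it[c+f(|u(0,x)|^2)]\big).$$
Its gradient is unbounded in time unless $|u(0,\cdot)|$ is constant. So the conclusion of the Theorem fails for such sites.

Our proof uses both the rationality of $P$ and the translation invariance of (1.1). We make no claim about irrational coefficients. Nor do we claim linear stability: the finite matrices in the Theorem may have non-real eigenvalues.

### 1.3 The hyperbolic NLS

Equation (1.2) governs the envelope of gravity wave packets on deep water [T]. See [GS] and the survey [SW] for the general theory. On tori, work has concentrated on Strichartz estimates and local well-posedness [Wy, BW, LZ]. The energy is indefinite and controls no positive Sobolev norm. Computations by Martin and Yuen [MY] showed energy leaking to high modes, and doubly periodic standing waves were computed in [VDF].

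Solutions of (1.2) that depend on one non-null space variable solve the integrable NLS. Apart from these, we know of no earlier construction with arbitrarily many frequencies. The Theorem gives them for generic sites in $\mathbb Z^2$. It applies equally to rational quadratic forms of any signature in any dimension, and to higher order anisotropic dispersion.

### 1.4 The lattice equation and the method

Put
$$\varepsilon=\delta^{2p},\qquad \omega=\omega^0+\varepsilon\alpha,\qquad g(z)=\varepsilon^{-1}f(\delta^2z)=\kappa z^p+O(\delta^2).$$
For a sequence $w$ on $\Lambda$, let $W^\pm(\varphi)=\sum_{m\in\Lambda_\pm}w_me^{im\cdot\varphi}$, $\varphi\in\mathbb T^b$. Write $[\,\cdot\,]_m$ for Fourier coefficients on $\mathbb T^b$, and set
$$\mathcal N(w)_m=\pm\big[g(W^+W^-)W^\pm\big]_m\quad(m\in\Lambda_\pm),\qquad \Delta=\operatorname{diag}\Big(\frac{\lambda(m)}\varepsilon-m\cdot\alpha\Big).\tag{1.7}$$
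If $w$ is real and even, then $W^-=\overline{W^+}$. In that case (1.4) solves (1.1) provided
$$F(w):=\Delta w+\mathcal N(w)=0.\tag{1.8}$$
The derivative of $F$ is
$$\mathcal H=\Delta+V(w),\qquad V(w)=\mathcal N'(w).\tag{1.9}$$
To interpret it, put $\varphi_j=k_j\cdot x-\omega_jt$, and expand the variations of $u$ and $\bar u$ as $\sum_{\Lambda_+}c_m(t)e^{im\cdot\varphi}$ and $\sum_{\Lambda_-}c_m(t)e^{im\cdot\varphi}$. The linearization of (1.1) and of its conjugate then lifts to $i\dot c=\varepsilon\mathcal Hc$.

We solve (1.8) by Newton's method with $\alpha$ fixed, and block-diagonalize $\mathcal H$ at the same time. The ansatz (1.4) expresses conservation of momentum, as in [GY, BFM]. As in [W, PP1], we bound the resonant blocks by a generic choice of sites, and control them by determinants that are polynomials in $a$. Non-selfadjoint blocks are handled by higher derivatives of determinants, as in [PP2, EGK].

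Two arguments replace the geometry of spheres.

- In sect. 2 we show that a long resonant chain contains the vertices of a $D$-dimensional parallelepiped with short edges. This contradicts (G1). The combinatorial step is the density form of Hilbert's cube lemma, due to Szemerédi [Sz].
- In sect. 4 we reduce infinitely many small divisor conditions to finitely many at each scale. The only structure used is that the translates of $\lambda$ are integer-valued and lie in a finite-dimensional space. The choice of a gap between scales is akin to the cuts of [PX]. Unlike in [EK, PX], no Töplitz property is propagated through the iteration. Blocks are compared directly, by means of their approximate invariant subspaces.

*Notations.* For $1\le\sigma\le2$, sequences and matrices on $\Lambda$ are measured by
$$\|w\|_\sigma=\sum_m|w_m|e^{\sigma|m|},\qquad \|X\|_\sigma=\sum_\nu e^{\sigma|\nu|}\sup_{m-m'=\nu}|X(m,m')|.\tag{1.10}$$
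Thus $\|XY\|_\sigma\le\|X\|_\sigma\|Y\|_\sigma$ and $\|Xw\|_\sigma\le\|X\|_\sigma\|w\|_\sigma$. Matrices of finite norm preserve the space of rapidly decreasing sequences, and so does $\Delta$. Identities involving $\Delta$ are understood on that space.

A norm without subscript is a Euclidean operator norm in finite dimension. We put $(Jw)_m=w_{-m}$.

## 2. Generic sites and resonant blocks

This section fixes $H$ and partitions $\Lambda$ into blocks of bounded diameter.

### 2.1 Preliminaries

**Lemma 2.1.** *For every $H$, the sites that are not $H$-generic lie in the zero set of a nonzero polynomial on $(\mathbb R^d)^b$. In particular, the $H$-generic sites have density one in $(\mathbb Z^d)^b$.*

*Proof.* Finitely many polynomials in $(k_1,\dots,k_b)$ occur in (G1) and (G2). We check that none vanishes identically.

Let $P_D$ be the top homogeneous part of $P$. Choose $v$ with $P_D(v)\ne0$, and take $k_j=t_jv$. The expression in (G1) becomes $D!\,P_D(v)\prod_j(\nu_j\cdot t)$, which is a nonzero polynomial in $t$.

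The part of degree $D$ of $\lambda(m)$ becomes $P_D(v)\big[(m\cdot t)^D-\sum m_jt_j^D\big]$. A point $m\in\Lambda_+$ other than the $e_j$ has at least two nonzero entries. So this polynomial contains a mixed monomial. $\square$

**Lemma 2.2.** *The polynomial $\det(\partial\Omega/\partial a)$ is not identically zero. In particular, $\Omega_1,\dots,\Omega_b$ are linearly independent.*

This twist property appears in [W, PP2]. Here is a short verification.

*Proof.* It suffices to show that the Hessian of $h$ is invertible at $I=e_1$. Put $q=p+1$ and $\gamma=q(q-1)$. For distinct $j,l>1$, its entries are
$$h_{11}=\gamma,\qquad h_{1j}=q\gamma,\qquad h_{jl}=\gamma^2,\qquad h_{jj}=\gamma^2/2.$$
The Schur complement of $h_{11}$ is $-q\gamma\,\mathbf 1\mathbf 1^{T}-\frac12\gamma^2I$, where $\mathbf 1=(1,\dots,1)^T$. It is negative definite. $\square$

Next we record the properties of the nonlinearity. The entry $V(w)(m,m')$ depends only on $m-m'$, $s(m)$ and $s(m')$. Hence
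$$V(w)\text{ commutes with translations by }\Lambda_0.\tag{2.1}$$
Also $\mathcal N(Jw)=-J\mathcal N(w)$ and $\Delta J=-J\Delta$. So if $w$ is even, then $F(w)$ is odd and $V(w)$ anticommutes with $J$.

The weighted $\ell^1$ norms are algebra norms for convolution. Thus for small $\delta$, and for $w$ and $w+w'$ in the ball $\|\cdot\|_\sigma\le40b$,
$$\begin{gathered}\|V(w)\|_\sigma\le c,\qquad \|V(w+w')-V(w)\|_\sigma\le c\|w'\|_\sigma,\\ \|\mathcal N(w+w')-\mathcal N(w)-V(w)w'\|_\sigma\le c\|w'\|_\sigma^2,\end{gathered}\tag{2.2}$$
with $c$ independent of $\delta$ and $\sigma$.

Let $\mathcal N^a$ and $V^a$ denote $\mathcal N(\mathbf a)$ and $V(\mathbf a)$ computed with $\kappa z^p$ in place of $g$. Their entries are polynomials in $a$. They are supported in $|m|\le2p+1$ and $|m-m'|\le2p$ respectively. For $|a_j|\le2$,
$$\|\mathcal N(\mathbf a)-\mathcal N^a\|_2+\|V(\mathbf a)-V^a\|_2\le c\delta^2.\tag{2.3}$$
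The mean of $|\sum a_je^{i\varphi_j}|^{2p+2}$ over $\mathbb T^b$ is $h(a_1^2,\dots,a_b^2)$. Differentiating in $a_j$ gives
$$\mathcal N^a_{e_j}=a_j\Omega_j(a).\tag{2.4}$$

### 2.2 Resonant chains

Let $R\ge1$. An *$R$-chain* is a finite sequence of distinct points of $\Lambda$ on which $\lambda$ is constant, with consecutive points at distance at most $R$. An *$R$-component* is a class of points joined by $R$-chains.

Define
$$c_0=\tfrac12,\qquad c_{j+1}=\frac{c_j}2\Big(\frac{c_j}{9R}\Big)^b,\qquad L(R)=\lceil4/c_D\rceil.$$
The function $L$ is nondecreasing, satisfies $L\ge8$, and depends only on $b$ and $D$.

**Lemma 2.3.** *If (G1) holds with $H\ge RL(R)$, then every $R$-chain has fewer than $L(R)$ points. Hence every $R$-component has diameter less than $RL(R)$.*

*Proof.* Suppose that a chain has $\ell\ge L(R)$ points. At least half of them lie in one of the sheets $\Lambda_\pm$. Call this subset $\mathcal C_0$. We construct vectors $\nu_1,\dots,\nu_D\in\Lambda_0\setminus\{0\}$ such that the sets
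$$\mathcal C_{j+1}=\{m\in\mathcal C_j:\ m+\nu_{j+1}\in\mathcal C_j\}$$
satisfy $\#\mathcal C_j\ge c_j\ell$, and $|\nu_{j+1}|\le4R/c_j$.

Assume that $n=\#\mathcal C_j\ge c_j\ell$. Then $n\ge4$. List $\mathcal C_j$ in the order of the chain. The $n-1$ gaps between successive indices have sum less than $\ell\le n/c_j$. Fewer than $n/4$ of them can exceed $4/c_j$, so at least $n/2$ do not.

For each such gap, the difference of the two points is a nonzero vector of $\Lambda_0$ of norm at most $4R/c_j$. There are at most $(9R/c_j)^b$ such vectors. One of them therefore occurs at least $c_{j+1}\ell$ times, and we take it as $\nu_{j+1}$.

Now pick $m\in\mathcal C_D$. All the points $m+\sum_{j\in\mathcal I}\nu_j$, with $\mathcal I\subset\{1,\dots,D\}$, belong to $\mathcal C_0$. Since $\lambda$ is constant on $\mathcal C_0$, its iterated difference at $m$ with steps $\nu_1,\dots,\nu_D$ is zero.

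On the other hand, $D\ge2$, so the linear term in (1.5) does not contribute to this difference. The difference therefore equals $\pm\mathsf P(k(\nu_1),\dots,k(\nu_D))$. As $|\nu_j|\le RL(R)\le H$, this contradicts (G1). $\square$

### 2.3 The blocks

For a finite set $C\subset\Lambda$, let $M_C(a)$ be the restriction to $C\times C$ of
$$V^a-\operatorname{diag}\big(m\cdot\Omega(a)\big).$$
There is a constant $K_1=K_1(b,p,D)$ such that
$$\|M_C(a)+(x\cdot\Omega(a))I\|\le|\kappa|K_1\tag{2.5}$$
whenever $a\in[0,1]^b$, $x\in C$ and $\operatorname{diam}C\le2pL(2p)$. By Lemma 2.2 and the equivalence of norms on $\mathbb R^b$, there is $K_2=K_2(b,p)>0$ such that
$$\max_{a\in[0,1]^b}|\nu\cdot\Omega(a)|\ge|\kappa|K_2|\nu|,\qquad\nu\in\mathbb R^b.\tag{2.6}$$
We fix
$$R=\big\lceil\max(2p,\,2K_1/K_2)\big\rceil,\qquad H=RL(R),$$
and assume from now on that the sites are $H$-generic.

The $R$-components will be called *blocks*. We write $\lambda_B$ for the value of $\lambda$ on a block $B$.

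**Proposition 2.4.**

1. *Every block has diameter less than $H$. If $B$ is a block, so is $-B$. The set $B_0=\{\pm e_1,\dots,\pm e_b\}$ is a block.*
2. *If $B\ne B'$ and $\lambda_B=\lambda_{B'}$, the determinant of the map $X\mapsto M_BX-XM_{B'}$ is a nonzero polynomial in $a$.*
3. *If $B\ne B_0$ and $\lambda_B=0$, then $\det M_B$ is a nonzero polynomial in $a$.*

*Proof.* The first two claims in (1) follow from Lemma 2.3 and the oddness of $\lambda$. The points of $B_0$ are at mutual distance $2\le R$. By (G2), every other zero of $\lambda$ has norm greater than $H\ge R+1$. So $B_0$ is a block.

Since $V^a$ has range $2p$, each $M_B$ is the direct sum of the matrices $M_C$ over the $2p$-components $C\subset B$. By Lemma 2.3, (2.5) applies to these components.

In case (2), take $2p$-components $C\subset B$ and $C'\subset B'$, and points $x\in C$, $x'\in C'$. Then $|x-x'|>R$. By (2.6), there is $a\in[0,1]^b$ with $|(x-x')\cdot\Omega(a)|>2|\kappa|K_1$. For this $a$, the spectra of $M_C$ and $M_{C'}$ are disjoint by (2.5). So the determinant of $X\mapsto M_CX-XM_{C'}$ is a nonzero polynomial. The determinant in (2) is the product of these polynomials.

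In case (3), every $x\in B$ has $|x|>R$. By (2.5) and (2.6) again, each $\det M_C$ is a nonzero polynomial. $\square$

## 3. The initial step

We now state what each stage of the iteration consists of, and construct the first one.

Fix a compact cube $\mathcal A\subset\mathbb R^b$ near which $\Omega$ has an analytic inverse branch $\alpha\mapsto a(\alpha)\in(0,1)^b$. From now on $a=a(\alpha)$, so that $\alpha=\Omega(a)$.

Choose $\rho_0\in(0,1)$ so that on the complex $\rho_0$-neighbourhood of $\mathcal A$ the branch is holomorphic, $|a_j|\le2$, and the matrix
$$\operatorname{diag}(a)\,\frac{\partial\Omega}{\partial a}\tag{3.1}$$
has a bounded inverse. Constants $c$, and those implicit in $O(\cdot)$, may depend on $P$, $f$, the sites and $\mathcal A$. They never depend on $\delta$, on the stage $r$, or on the blocks considered.

Put $Q=(2H+1)^{2b}$ and
$$\sigma_r=1+2^{-r},\qquad \eta_r=\delta^{(3/2)^{r+1}},\qquad N_r=4^r(\log\delta)^2,\qquad \rho_{r+1}=\rho_rN_r^{-\tau-2}.$$
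The exponent $\tau=\tau(b,p,D)$ is given in (4.3). Since $\log(N_r/\rho_{r+1})\le c(r+1)^2\log|\log\delta|$, for each fixed $A>0$ and small $\delta$ we have
$$(N_r/\rho_{r+1})^A\le\eta_r^{-1/4},\qquad e^{-(\sigma_r-\sigma_{r+1})N_r}\le\eta_r\qquad\text{for all }r\ge0.\tag{3.2}$$

**Definition.** *Stage $r$* consists of a Borel set $\mathcal A_r\subset\mathcal A$, a sequence $w_r$, and matrices $\Phi_r,Z_r,E_r$. Their entries are holomorphic in $\alpha$ on the open complex $\rho_r$-neighbourhood $\mathcal O_r$ of $\mathcal A_r$, and real for real $\alpha$. We require (S1)–(S3) on $\mathcal O_r$, and (S4) on $\mathcal A$.

- **(S1)** The sequence $w_r$ is even and $Z_r$ is block diagonal. The matrix $\Phi_r$ commutes with $J$, while $Z_r$ and $E_r$ anticommute with $J$.
- **(S2)** We have
$$(\Delta+V(w_r))\Phi_r=\Phi_r(\Delta+Z_r+E_r),\qquad \|F(w_r)\|_{\sigma_r}+\|E_r\|_{\sigma_r}\le\eta_r.$$
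- **(S3)** Each of $\|w_r-\mathbf a\|_{\sigma_r}$, $\|\Phi_r-I\|_{\sigma_r}$ and $\|Z_r-Z_0\|_{\sigma_r}$ is at most $(1-2^{-r-1})\delta$.
- **(S4)** There is a block diagonal matrix $\widetilde Z_r$, with real smooth entries on $\mathcal A$, which equals $Z_r$ on $\mathcal A_r$ and satisfies
$$\|\partial_\alpha^\beta(\widetilde Z_r-Z_0)\|_1\le(1-2^{-r-1})\delta,\qquad|\beta|\le Q.$$

**Lemma 3.1.** *For small $\delta$, stage $0$ exists with $\mathcal A_0=\mathcal A$. The matrix $Z_0$ is independent of $\delta$, and on every block*
$$(\Delta+Z_0)|_B=\varepsilon^{-1}\lambda_BI+M_B(a).\tag{3.3}$$

*Proof.* By (G2), $\lambda$ does not vanish on the support of $\mathcal N^a$ outside $B_0$. At those points put
$$(w_0)_m=-\varepsilon\,\mathcal N^a_m/\lambda(m),$$
and elsewhere put $(w_0)_m=\mathbf a_m$. Then $w_0$ is even and $\|w_0-\mathbf a\|_2\le c\varepsilon$.

By (2.4), $\Delta\mathbf a+\mathcal N^a$ vanishes on $B_0$. Off $B_0$, the definition of $w_0$ cancels $\mathcal N^a$ up to $O(\varepsilon)$. With (2.2) and (2.3), this gives $\|F(w_0)\|_2\le c\delta^2$.

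Let $Z_0$ consist of the entries $V^a(m,m')$ with $\lambda(m)=\lambda(m')$. It is block diagonal because $2p\le R$, and (3.3) holds. Define
$$X(m,m')=\frac{\varepsilon V^a(m,m')}{\lambda(m')-\lambda(m)}\quad\text{if }\lambda(m)\ne\lambda(m'),$$
and $X(m,m')=0$ otherwise. The denominators are nonzero integers. Hence $\|X\|_2\le c\varepsilon$ and $[\Delta,X]=Z_0-V^a+O(\varepsilon)$.

With $\Phi_0=I+X$, we obtain
$$(\Delta+V(w_0))\Phi_0-\Phi_0(\Delta+Z_0)=O(\delta^2)$$
in $\|\cdot\|_2$. Define $E_0$ by writing the left side as $\Phi_0E_0$. The matrix $X$ commutes with $J$, which gives (S1). The bounds in (S2) and (S3) hold for small $\delta$. In (S4), take $\widetilde Z_0=Z_0$. $\square$

## 4. The small divisors

Throughout this section stage $r$ is given, $N=N_r$, and $\alpha$ is real.

For a block $B$, let $x_B$ be its lexicographically first point. Write
$$(\Delta+Z_r)|_B=z_BI+A_B,\qquad z_B=\varepsilon^{-1}\lambda_B-x_B\cdot\alpha.$$
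Thus $A_B=Z_r|_B-\operatorname{diag}((m-x_B)\cdot\alpha)$, and $\|A_B\|\le c$.

To treat all divisors together, we add a formal block $*$ with one element and with $x_*=0$, $\lambda_*=z_*=0$, $A_*=0$. A *pair* is either $(B,B')$ with $B,B'$ distinct blocks, or $(B,*)$ with $B\ne B_0$. To a pair we attach
$$\nu=x_B-x_{B'},\qquad n=\lambda_B-\lambda_{B'},\qquad t=z_B-z_{B'}=\frac n\varepsilon-\nu\cdot\alpha,$$
and the operator on $B\times B'$ matrices
$$SX=tX+A_BX-XA_{B'}.\tag{4.1}$$
It acts on a space of dimension at most $Q$. For the pair $(B,*)$, it is just $(\Delta+Z_r)|_B$.

Fix a constant $K$ such that $\|S-tI\|\le K-1$ for all pairs. The Neumann series and Cramer's rule give
$$\|S^{-1}\|\le1\ \text{ if }|t|>K,\qquad \|S^{-1}\|\le c\,|\det S|^{-1}\ \text{ if }|t|\le K.\tag{4.2}$$
Set
$$n_0=2\binom{b+D}{D},\qquad \vartheta=2Q\big((b+1)(n_0+1)+1\big),\qquad \tau=\vartheta^{n_0+1}.\tag{4.3}$$

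**Proposition 4.1.** *There are Borel sets $\mathcal R,\mathcal R_r\subset\mathcal A$, with $\mathcal R$ independent of $r$ and*
$$\lim_{\delta\to0}\operatorname{meas}\mathcal R=0,\qquad \operatorname{meas}\mathcal R_r\le c/N_r,$$
*such that for every $\alpha\in\mathcal A_{r+1}:=\mathcal A_r\setminus(\mathcal R\cup\mathcal R_r)$ and every pair with $|\nu|\le2N$,*
$$\|S^{-1}\|\le cN^\tau.$$

The difficulty is that infinitely many pairs have $|\nu|\le2N$. The proof uses three lemmas.

### 4.1 A single pair

**Lemma 4.2.** *There is a constant $\nu_0$, independent of $\delta$ and $r$, such that for every pair with $|\nu|\ge\nu_0$ and every $\gamma\in(0,1)$,*
$$\operatorname{meas}\{\alpha\in\mathcal A_r:\ |t|\le K,\ |\det S|\le\gamma\}\le c\gamma^{1/Q}.$$

*Proof.* Replace $Z_r$ by $\widetilde Z_r$. This leaves $S$ unchanged on $\mathcal A_r$ and defines it on all of $\mathcal A$. If $S$ has dimension $q\le Q$, then
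$$\det S=t^q+\sum_{l<q}\beta_l(\alpha)t^l.$$
By (S4), the real functions $\beta_l$ are uniformly bounded in $C^Q(\mathcal A)$.

Choose $j$ with $|\nu_j|\ge|\nu|/b$. A line parallel to $e_j$ meets $\mathcal A\cap\{|t|\le K\}$ in an interval. On that interval,
$$\partial_{\alpha_j}^q\det S=q!\,(-\nu_j)^q+O(|\nu|^{q-1}).$$
This has modulus at least $1$ when $\nu_0$ is large.

We use the classical sublevel estimate [CCW, sect. 2]: if $\phi$ is a real $C^q$ function with $|\phi^{(q)}|\ge1$ on an interval, then $\{|\phi|\le\gamma\}$ has measure at most $c_q\gamma^{1/q}$ there. Fubini's theorem completes the proof. $\square$

### 4.2 Finitely many types

Call a pair *relevant* if $B'\ne*$, $|\nu|\le2N$ and $|n|\le N$. For such a pair put $x=x_B$ and
$$\Xi=\{\mu\in\Lambda-x:\ |\mu|\le4N\},\qquad \phi(\mu)=\lambda(x+\mu)-\lambda(x).$$
The sets $\Lambda-x$ and $\Xi$ depend only on $s(x)$. Since $N\ge H$ for small $\delta$, the set $(B\cup B')-x$ lies in $\{|\mu|\le3N\}$. Define
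$$T_j=N^{\vartheta^j},\qquad 0\le j\le n_0+1.$$

**Lemma 4.3.** *The relevant pairs can be divided into types, each carrying an index $j\in\{0,\dots,n_0\}$ and a set $\Sigma\subset\Xi$, so that the following hold.*

1. *There are at most $cT_j^{(b+1)(n_0+1)}$ types of index $j$.*
2. *All pairs of one type have the same $s(x)$, $B-x$, $B'-x$ and $\phi|_\Sigma$.*
3. *For each pair of that type, $(B\cup B')-x\subset\Sigma$, and $|\phi|>T_{j+1}$ on $\Xi\setminus\Sigma$.*

*Proof.* Let $\mathcal P$ be the space of functions on $\Lambda-x$ that are polynomials of degree at most $D$ on each of the two sheets. It depends only on $s(x)$, has dimension at most $n_0$, and contains $\phi$.

Let $\operatorname{ev}_\mu\in\mathcal P^*$ be evaluation at $\mu$, and put
$$\mathcal U_j=\operatorname{span}\{\operatorname{ev}_\mu:\ \mu\in\Xi,\ |\phi(\mu)|\le T_j\}.$$
These $n_0+2$ subspaces increase with $j$. So $\mathcal U_j=\mathcal U_{j+1}$ for some $j\le n_0$. Choose such a $j$, and a basis $\operatorname{ev}_{\mu_1},\dots,\operatorname{ev}_{\mu_l}$ of $\mathcal U_j$ with $\mu_i\in\Xi$ and $|\phi(\mu_i)|\le T_j$. The type of the pair is the list
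$$j,\quad s(x),\quad B-x,\quad B'-x,\quad (\mu_i,\phi(\mu_i))_{i\le l}.$$
The values of $\phi$ are integers. Hence the number of lists with index $j$ is at most $cN^b(N^bT_j)^{n_0}$. Since $N\le T_j$, this proves (1).

Let $\Sigma=\{\mu\in\Xi:\operatorname{ev}_\mu\in\mathcal U_j\}$. The type determines $\Sigma$. By linearity it also determines $\phi|_\Sigma$, which proves (2).

Finally, if $\mu\in\Xi$ and $|\phi(\mu)|\le T_{j+1}$, then $\operatorname{ev}_\mu\in\mathcal U_{j+1}=\mathcal U_j$, so $\mu\in\Sigma$. Since $|\phi|\le N$ on $(B\cup B')-x$, this proves (3). $\square$

In particular, pairs of the same type have the same $\nu$, $n$ and $t$.

**Lemma 4.4.** *Let $S$ and $S^\sharp$ be the operators of two pairs of the same type, of index $j$. If $\alpha\in\mathcal A_r$ and $|t|\le K$, then*
$$|\det S-\det S^\sharp|\le c/T_{j+1}.$$

*Proof.* The pairs are $(B,B')$ and $(B+y,B'+y)$ for some $y\in\Lambda_0$. Write $T=T_{j+1}$ and $\mathcal H=\Delta+V(w_r)$. Note that $N^2\le T\le N^\tau$. By (3.2), $\eta_r+e^{-N}\le c/T$.

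Let $U$ be translation by $y$. Let $\chi$ and $\chi^\sharp$ be the coordinate projections onto $x+\Sigma$ and $x+y+\Sigma$, so that $U\chi=\chi^\sharp U$.

Let $C$ be either $B$ or $B'$, and put $z=z_C$, $z^\sharp=z_{C+y}$. By Lemma 4.3, for $m\in x+\Sigma$ the diagonal entry of $\Delta-z$ at $m$ equals that of $\Delta-z^\sharp$ at $m+y$. With (2.1), this gives
$$U\chi(\mathcal H-z)\chi=\chi^\sharp(\mathcal H-z^\sharp)\chi^\sharp U.\tag{4.4}$$

Let $\Psi$ consist of the columns of $\Phi_r$ indexed by $C$. Let $\Psi^\sharp$ consist of the rows of $\Phi_r^{-1}$ indexed by $C+y$. In this proof, $O(\cdot)$ bounds the sum of the moduli of the entries. By (S2) and (S3), $\Psi$ and $\Psi^\sharp$ are $O(1)$, and
$$(\mathcal H-z)\Psi=\Psi A_C+O(\eta_r),\qquad \Psi^\sharp(\mathcal H-z^\sharp)=A_{C+y}\Psi^\sharp+O(\eta_r).\tag{4.5}$$

We first show that $\Psi$ is small off $x+\Sigma$. Since $V(w_r)$ is bounded, (4.5) gives $(\Delta-z)\Psi=O(1)$. On $x+(\Xi\setminus\Sigma)$, the diagonal entries of $\Delta-z$ have modulus at least
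$$\varepsilon^{-1}(T-N)-cN\ge T.$$
Points outside $x+\Xi$ are at distance at least $N$ from $C$, so their total contribution to $\Psi$ is $O(e^{-N})$. The same argument applies to $\Psi^\sharp$. Therefore
$$(I-\chi)\Psi=O(1/T),\qquad \Psi^\sharp(I-\chi^\sharp)=O(1/T).$$

Because $\Delta$ is diagonal, $\chi(\mathcal H-z)(I-\chi)=\chi V(w_r)(I-\chi)$, and similarly for $(I-\chi^\sharp)(\mathcal H-z^\sharp)\chi^\sharp$. So (4.5) yields
$$\chi(\mathcal H-z)\chi\Psi=\chi\Psi A_C+O(1/T),$$
$$\Psi^\sharp\chi^\sharp(\mathcal H-z^\sharp)\chi^\sharp=A_{C+y}\Psi^\sharp\chi^\sharp+O(1/T).$$
Multiply (4.4) by $\Psi^\sharp$ on the left and by $\Psi$ on the right. With $\Gamma=\Psi^\sharp U\chi\Psi$, we obtain
$$\Gamma A_C=A_{C+y}\Gamma+O(1/T).$$

Identify $C+y$ with $C$. Since $C\subset x+\Sigma$, (S3) gives $\Gamma=I+O(\delta)$. Hence $A_{C+y}=\Gamma A_C\Gamma^{-1}+O(1/T)$.

Applying this to $C=B$ and to $C=B'$, we see that $S^\sharp$ is within $O(1/T)$ of an operator similar to $S$. These operators have bounded norm and dimension, so the estimate on the determinants follows. $\square$

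### 4.3 Proof of Proposition 4.1

By (4.2), it suffices to ensure that $|\det S|\ge N^{-\tau}$ whenever $|t|\le K$. There are three cases.

*(a) Pairs with $|\nu|<\nu_0$.* For small $\delta$, the condition $|t|\le K$ forces $n=0$. Replace $Z_r$ by $Z_0$ in $S$. By (3.3) and Proposition 2.4, the determinant is then a nonzero polynomial in $a$, independent of $\delta$. It is determined by $\nu$, the sets $B-x_B$ and $B'-x_{B'}$, and the numbers $s(x_B)$ and $s(x_{B'})$. So only finitely many polynomials arise.

Let $\mathcal R$ be the set of $\alpha\in\mathcal A$ at which one of them has modulus less than $2/N_0$. Its measure tends to zero with $\delta$. Off $\mathcal R$, (S3) gives
$$|\det S|\ge2/N_0-c\delta\ge1/N_0\ge N^{-\tau}.$$

*(b) Pairs $(B,*)$ with $\nu_0\le|\nu|\le2N$.* There are at most $cN^b$ of them. For each, remove the set in Lemma 4.2 with $\gamma=N^{-\tau}$. The total measure removed is at most $cN^{b-\tau/Q}\le c/N$.

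*(c) Pairs with $B'\ne*$ and $\nu_0\le|\nu|\le2N$.* If $|t|\le K$, then $|n|\le\varepsilon(K+cN)\le N$, so the pair is relevant.

Choose one representative of each type with $|\nu|\ge\nu_0$. For a type of index $j$, remove the set that Lemma 4.2 attaches to its representative, with $\gamma=2T_{j+1}^{-1/2}$. By Lemma 4.3 and (4.3), the total measure removed is at most
$$c\sum_{j=0}^{n_0}T_j^{(b+1)(n_0+1)}\,T_j^{-\vartheta/(2Q)}=c\sum_{j=0}^{n_0}T_j^{-1}\le\frac cN.$$
For the remaining $\alpha$ with $|t|\le K$, Lemma 4.4 shows that every pair of that type satisfies
$$|\det S|\ge2T_{j+1}^{-1/2}-cT_{j+1}^{-1}\ge T_{j+1}^{-1/2}\ge N^{-\tau}.$$

Let $\mathcal R_r$ be the union of the sets removed in (b) and (c). $\square$

## 5. Proof of the Theorem

### 5.1 The inductive step

**Lemma 5.1.** *If $\delta$ is small, independently of $r$, then stage $r$ can be continued to stage $r+1$, with the set $\mathcal A_{r+1}$ of Proposition 4.1.*

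*Proof.* We drop the index $r$ from $w,\Phi,Z,E,N,\eta,\sigma$.

*(i) The divisors on $\mathcal O_{r+1}$.* Consider a pair with $|\nu|\le2N$. Move $\alpha\in\mathcal A_{r+1}$ by less than $\rho_{r+1}$ in $\mathbb C^b$. By Cauchy's estimate, $S$ changes by at most
$$c(N+\rho_r^{-1})\rho_{r+1}\le cN^{-\tau-1}.$$
Thus the bound $\|S^{-1}\|\le cN^\tau$ extends to $\mathcal O_{r+1}$.

It remains to treat the restriction of $\Delta+Z$ to $B_0$. It maps even vectors to odd vectors. Use the values at $e_1,\dots,e_b$ as coordinates on both spaces. By (2.4) and $\alpha=\Omega(a)$, the matrix of $\Delta+Z_0$ in these coordinates is
$$\big(\partial_{a_l}(a_j\Omega_j)\big)_{j,l}-\operatorname{diag}(\alpha)=\operatorname{diag}(a)\,\frac{\partial\Omega}{\partial a}.$$
By (3.1) and (S3), $\Delta+Z$ is therefore an isomorphism from even to odd vectors on $B_0$, with bounded inverse.

*(ii) Correction of the solution.* The sequence $G=\Phi^{-1}F(w)$ is odd, and $\|G\|_\sigma\le2\eta$. Let $\Pi$ be the projection onto the union of the blocks that meet $\{|m|\le N\}$. It commutes with $J$, and these blocks have $|x_B|\le2N$.

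By (i), there is a unique even $\zeta$ in the range of $\Pi$ with
$$(\Delta+Z)\zeta=-\Pi G.$$
Off $B_0$, evenness follows from the uniqueness of the solution. Since blocks have bounded diameter, $\|\zeta\|_\sigma\le cN^\tau\eta$.

Set $w_{r+1}=w+\Phi\zeta$. By (S2) and (2.2),
$$F(w_{r+1})=\Phi\big((I-\Pi)G+E\zeta\big)+O(\|\zeta\|_\sigma^2).$$
The sequence $(I-\Pi)G$ is supported in $|m|>N$. So (3.2) gives
$$\|F(w_{r+1})\|_{\sigma_{r+1}}\le cN^{2\tau}\eta^2.\tag{5.1}$$

*(iii) Correction of the conjugation.* Put
$$\widehat E=E+\Phi^{-1}\big(V(w_{r+1})-V(w)\big)\Phi.$$
Then $\|\widehat E\|_\sigma\le cN^\tau\eta$ and
$$(\Delta+V(w_{r+1}))\Phi=\Phi(\Delta+Z+\widehat E).$$
Split $\widehat E=Y+E'+E''$. Here $Y$ is the block diagonal part, and $E'$ consists of the submatrices on $B\times B'$ with $0<\operatorname{dist}(B,B')\le N$. The remainder $E''$ is supported in $|m-m'|>N$. All three parts anticommute with $J$.

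The pairs occurring in $E'$ have $|\nu|\le N+2H\le2N$. Define $X_{BB'}=-S^{-1}E'_{BB'}$ for these pairs, and $X_{BB'}=0$ otherwise. Then
$$[\Delta+Z,X]=-E'.$$
The matrix $JXJ$ solves the same equation and is supported on the same pairs of blocks. Hence $JXJ=X$.

An entry of $X$ on the diagonal $m-m'=\mu$ is at most $cN^\tau$ times the supremum of the entries of $\widehat E$ on the diagonals within distance $2H$ of $\mu$. Consequently $\|X\|_\sigma\le cN^{2\tau}\eta$.

Set
$$\Phi_{r+1}=\Phi(I+X),\qquad Z_{r+1}=Z+Y,\qquad E_{r+1}=(I+X)^{-1}\big(E''+\widehat EX-XY\big).$$
The identity
$$(\Delta+Z+\widehat E)(I+X)-(I+X)(\Delta+Z+Y)=E''+\widehat EX-XY$$
gives the conjugacy in (S2). By (3.2),
$$\|E_{r+1}\|_{\sigma_{r+1}}\le cN^{3\tau}\eta^2.\tag{5.2}$$

*(iv) Verification of stage $r+1$.* The construction preserves holomorphy, reality and (S1). By (3.2), the right sides of (5.1) and (5.2) have sum at most $\eta^{3/2}=\eta_{r+1}$. This proves (S2).

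The increments of $w$, $\Phi$ and $Z$ are at most
$$cN^{2\tau}\eta\le\eta^{3/4}\le2^{-r-2}\delta,$$
which proves (S3).

For (S4), choose a real smooth function $\psi$ on $\mathbb R^b$ that equals $1$ on $\mathcal A_{r+1}$, is supported within distance $\rho_{r+1}/2$ of that set, and satisfies $|\partial^\beta\psi|\le c\rho_{r+1}^{-|\beta|}$ for $|\beta|\le Q$. Put $\widetilde Z_{r+1}=\widetilde Z_r+\psi Y$. By Cauchy's estimates and (3.2), the derivatives of $\psi Y$ of order at most $Q$ have norm at most
$$c\rho_{r+1}^{-Q}N^\tau\eta\le\eta^{3/4}\le2^{-r-2}\delta.\qquad\square$$

### 5.2 Passage to the limit

*Proof of the Theorem.* By Lemmas 3.1 and 5.1, all stages exist for small $\delta$. Let $\mathcal A_\infty=\bigcap_r\mathcal A_r$. Proposition 4.1 gives
$$\operatorname{meas}(\mathcal A\setminus\mathcal A_\infty)\le\operatorname{meas}\mathcal R+c\sum_rN_r^{-1}\longrightarrow0\qquad(\delta\to0).\tag{5.3}$$

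Fix $\alpha\in\mathcal A_\infty$. The sequences $w_r$, $\Phi_r$, $Z_r$ converge in $\|\cdot\|_1$ to limits $w$, $\Phi$, $Z$. The sequence $w$ is real and even, $Z$ is block diagonal, and
$$\|w-\mathbf a\|_1\le\delta,\qquad\|\Phi-I\|_1\le\delta.$$
Taking limits entry by entry in (S2), we get
$$F(w)=0,\qquad(\Delta+V(w))\Phi=\Phi(\Delta+Z).$$
The first identity shows that (1.4) solves (1.1), with $\omega=\omega^0+\delta^{2p}\Omega(a)$. The second is the reducibility statement, since a block has at most $(2H+1)^b$ points.

By Lemma 2.2, $\Omega$ is a local diffeomorphism on an open subset of $(0,1)^b$ of full measure. Each compact subset of this open set is covered by finitely many sets $a(\mathcal A)$, with $\mathcal A$ as in sect. 3. By (5.3), the set of amplitudes for which the above conclusions hold has inner measure tending to $1$ as $\delta\to0$.

Finally, for $\nu\in\mathbb Z^b\setminus\{0\}$, the function $a\mapsto\nu\cdot\Omega(a)$ is a nonzero homogeneous polynomial of degree $2p$. So the components of $\omega$ are rationally independent for all $a$ outside a null set. Remove this null set, and the amplitudes with some $a_j\le\delta$. A compact subset of the remaining amplitudes, whose measure is within $\delta$ of their inner measure, serves as $\mathcal G_\delta$. $\square$
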